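# The Poincaré line bundle, unstable Higgs bundles and derived Hitchin fibers

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1. The classical limit and singular Hitchin fibers

Fix an algebraically closed field $k$ of characteristic zero, a smooth projective curve $X$ of genus $g\ge 2$, a line bundle $L$ of degree $l$, and Langlands dual reductive groups $G,\check G$. The two stacks of $L$-valued Higgs bundles have a common Hitchin base $H$. For $a\in H$, the classical limit of the geometric Langlands correspondence asks for an equivalence
$$\mathrm{QCoh}(\mathcal Higgs_{G,a})\simeq \mathrm{QCoh}(\mathcal Higgs_{\check G,a}).\tag{1.1}$$

For smooth cameral covers this is due to Donagi–Pantev [DP] and Chen–Zhu [CZ]. For $GL_n$, Arinkin [A1, A2] treated integral spectral curves, and Melo–Rapagnetta–Viviani [MRV] treated fine compactified Jacobians of reduced ones. Pădurariu and Toda [PT] proposed a modified conjecture, and Toda [To] proved cases of it in type A beyond the elliptic locus.

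For general groups, Arinkin–Fedorov [AF] obtained a partial Fourier–Mukai transform for integral Hitchin fibers. Frenkel–Teleman [FT] computed the cohomology of $\mathcal O$ on the whole stack of Higgs bundles.

Our starting point is the theorem of Li [Li]. It says that a Poincaré line bundle embeds $\mathrm{QCoh}(\mathcal Higgs^{reg}_{G,a})$ in the right side of (1.1). Li assumes that the cameral cover is integral, that $l>2g$, and that the $\delta$-strata of $H$ have the expected codimension. We prove the same statement for every cameral cover, with no assumption on strata, and down to $l=g$. In particular $L=\omega_X$ is allowed.

### 1.2. Summary of the article

As in [Li], a square root of $L$ is fixed, so that there is a Kostant section $\epsilon$. We assume
$$l>0,\qquad H^1(X,L^{d_i})=0\ \text{ for every degree } d_i\ge2 \text{ of the Weyl group}.\tag{$*$}$$
The second condition says that the semisimple part of the Hitchin base is unobstructed. Both conditions hold if $l\ge g$.

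Let $\mathcal T_a\simeq\mathcal Higgs^{reg}_{G,a}$ be the stack of torsors under the regular centralizer of $G$, with unit $e:\operatorname{Spec}k\to\mathcal T_a$. Let $\mathcal M_a$ be the derived Hitchin fiber for $\check G$, with no stability condition. It is an ordinary stack when $l\ge 2g-2$ [CFHM, Theorem B]. Put
$$D=l|R^+|+r(g-1)+z,$$
where $R^+$ is the set of positive roots, $r$ is the rank and $z=\dim Z(G)$. This is the number $d+zg$ of [Li]. We construct a Poincaré line bundle $\mathcal P$ on $\mathcal T_a\times\mathcal M_a$ and prove the following.

**Theorem 1.1.** *Assume $(*)$. For every $a\in H$ we have $Rp_{1*}\mathcal P\simeq e_*(k)[-D]$.*

**Theorem 1.2.** *Assume $(*)$. For every $a\in H$ the functor*
$$\Phi:\mathrm{QCoh}(\mathcal T_a)\to\mathrm{QCoh}(\mathcal M_a),\qquad F\mapsto p_{2*}(p_1^*F\otimes\mathcal P)$$
*is fully faithful.*

As in [A1, AF, Li], we compare the amplitude of a complex with the codimension of its support. There are two new difficulties.

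First, $\mathcal T_a$ may have infinitely many components, and then the unstable bundles cannot be discarded. For example, let a smooth $GL_2$ spectral curve degenerate to two components. Twisting by one component gives a point $\alpha\ne0$ in the closure of the unit section. By semicontinuity, $\mathcal P_\alpha$ has cohomology on the semistable locus. Theorem 1.1 says that the unstable strata cancel it. We control them by moving the stability condition to infinity in the direction of $\alpha$.

Second, the codimension estimate is insufficient for $l\le 2g-2$, and for $l<2g-2$ the fibers can have excess dimension. We write the Higgs stack as a derived zero locus in the stack for a larger line bundle. We then prove a comparison theorem for each term of the Koszul complex.

We do not prove (1.1). In fact, with its usual normalization, it fails for the nilpotent cone (Proposition 4.11).

### 1.3. Organization of the paper

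Section 2 collects known facts. Section 3 bounds cohomology on $\mathcal M_a$ by cohomology on the semistable locus. Section 4 constructs $\mathcal P$ and proves the theorems. Appendix A treats local cohomology along Harder–Narasimhan strata, and Appendix B contains two estimates on the Hitchin base.

### 1.4. Notations

Functors between categories $\mathrm{QCoh}$ are derived. Fibers are taken over geometric points. We write $T,\check T$ for the Cartan tori, $\mathfrak t=\operatorname{Lie}T$, $W$ for the Weyl group, and $\pi:\widetilde X\to X$ for the cameral cover. The Deligne pairing of a $T$-torsor and a $\check T$-torsor on $\widetilde X$ is $\langle\ ,\ \rangle$.

**We assume $l>2g$ everywhere except in Subsections 4.3 and 4.4.**

## 2. Review about Higgs bundles

### 2.1. The Hitchin fibration

Let $h:\mathcal M\to H$ be the Hitchin fibration for $\check G$. Let $H^0\subset H^\heartsuit$ be the loci where $\widetilde X$ is smooth, respectively reduced.

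A *filtration* of $(E,\phi)$ is a reduction of $E$ to the parabolic of a cocharacter $\lambda$, such that $\phi$ has weights $\geq0$. A *$\Theta$-stratum* of a stack is a union of components of its stack of filtrations that embeds as a closed substack [HL]. An open part of a $\Theta$-stratum which is stable under passing to the associated graded is a $\Theta$-stratum of the corresponding open substack.

**Proposition 2.1.**

1. *The components $\mathcal M^\nu$, $\nu\in\pi_1(\check G)$, are normal local complete intersections. The map $h$ is flat, with fibers of the expected dimension $D-z$* [CFHM, Theorem B].
2. *The semistable locus of $\mathcal M^\nu$ has a good moduli space, proper over $H$, with fibers of dimension $D$* [CFHM, Theorem C].
3. *For any curve and line bundle, the Harder–Narasimhan filtrations define a $\Theta$-stratification. Its truncations are quasi-compact, and its centers are stacks of semistable Higgs bundles for Levi subgroups.* (See [HZ, §4] for the twist of $\omega_X$ by an effective divisor. The stack for any other line bundle is closed in one of these.)
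4. *Over $H^\heartsuit$, the stack $\mathcal M$ is smooth and the regular locus is dense in each fiber. Over $H^0$ all Higgs bundles are regular* [N, 4.14.1, 4.16.1, 4.7.7].

For $a\in H$, let $C$ be the normalization of one component of $\widetilde X_{a,red}$. The group $W$ permutes the components transitively. Let $W_C$ be the stabilizer of $C$, and put
$$\mathfrak a=X_*(\check T)_{\mathbb Q}^{W_C}.$$
We call $a$ *elliptic* if $a\in H^\heartsuit$ and $\dim\mathfrak a=z$. Equivalently, $a\in H^\heartsuit$ does not come from a proper Levi subgroup. Such points form an open set $H^{ell}$. Over it all Higgs bundles are stable, and $\mathcal M^\nu$ is a proper Deligne–Mumford stack modulo the connected center.

### 2.2. Regular centralizers and the Abel–Jacobi map

For the following facts see [N, §§2, 4], [CZ, §3] and [Li, §3].

The regular centralizer $J$ is open in $(\pi_*T)^W$, and $\operatorname{Lie}J=\bigoplus L^{1-d_i}$. As soon as $l>0$, we have $H^0(X,J)=Z(G)$. Hence the stack $\mathcal T$ of $J$-torsors is a $Z(G)$-gerbe over a group algebraic space $\mathbf T$, smooth of dimension $D$ over $H$. The unit $e:H\to\mathcal T$ is affine. We use $\check J,\check{\mathcal T},\check{\mathbf T}$ for $\check G$. The stack $\check{\mathcal T}$ acts on $\mathcal M$ by *translations*.

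A $J$-torsor $\alpha$ induces a $W$-equivariant $T$-torsor $\alpha_T$ on $\widetilde X$. The norm $Nm:\pi_*T\to J$ satisfies
$$Nm(\alpha_T)=|W|\alpha,\qquad Nm(\mathcal F)_T=\bigotimes_w w\mathcal F.$$
For $\tilde x$ in the unramified locus $\widetilde X^{un}$ and $\mu\in X_*(T)$, put $AJ(\tilde x,\mu)=Nm(\mu_*\mathcal O(\tilde x))$. If $a\in H^\heartsuit$, the norm is surjective on torsors by Tsen's theorem, so every $J$-torsor is a sum of such points.

A $\check G$-Higgs bundle $E$ gives a $\check T$-torsor $E_{\tilde x}$, the fiber at $\tilde x$ of $\mathrm{Isom}(\epsilon,E)$.

### 2.3. Homology and supports

Let $U\subset\mathcal M$ be a Harder–Narasimhan truncation. It is the quotient by $GL_n$ of a quasi-projective scheme with a linearized ample bundle. So $\mathrm{QCoh}(U)$ is compactly generated by perfect complexes and satisfies the Künneth formula [BFN].

By Proposition 2.1 and Lemma A.1(3), $h_*$ sends perfect complexes on $U$ to perfect complexes. Hence $h^*$ has a $\mathrm{QCoh}(H)$-linear left adjoint, given on perfect complexes by $A\mapsto(h_*A^\vee)^\vee$.

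Take the colimit over $U$. For every $B\to H$, pullback along $p:B\times_H\mathcal M\to B$ then has a left adjoint $p_+$. It commutes with pullback and with quasi-compact pushforward in $B$, and $(p_+A)^\vee=p_*(A^\vee)$. If $A$ is a vector bundle, then $p_+A$ lies in degrees $\le0$, because $h$ is flat.

These complexes need not be coherent. We write $\operatorname{supp}N$ for the set of points at which the derived fiber of $N$ is nonzero.

**Lemma 2.2.** *Let $N$ be a complex on a smooth scheme. Let $\mathfrak p$ be a point of codimension $c$ at which the fiber of $N$ lies in degrees $\ge-n$.*

1. *$R\Gamma_{\mathfrak p}(N_{\mathfrak p})$ lies in degrees $\ge c-n$, and it vanishes if $\mathfrak p\notin\operatorname{supp}N$.*
2. *If $N$ lies in degrees $\le j$ and $\mathfrak p$ has minimal codimension in $\operatorname{supp}N$, then $c\le n+j$.*

*Proof.* We have $R\Gamma_{\mathfrak p}(N_{\mathfrak p})=N\otimes I[-c]$, where $I$ is the injective hull of the residue field. Since $I$ is a union of modules of finite length, (1) follows.

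The Cousin filtration of $N$ is finite, and its quotients are sums of these local cohomology complexes. Thus in (2) we have $N_{\mathfrak p}=R\Gamma_{\mathfrak p}(N_{\mathfrak p})\neq0$, and (1) applies. ∎

In particular, a complex with empty support is zero. On $\mathcal T$ we apply the lemma using étale charts of $\mathbf T$ that lift to $\mathcal T$.

## 3. Variation of stability

Fix $a\in H$. The stability conditions below are a version, for arbitrary $a$, of the $\xi$-stability of Chaudouard–Laumon [CL].

### 3.1. Twisted Harder–Narasimhan filtrations

Choose a faithful self-dual representation $V$ of $\check G$. Its trace form is an inner product on $X_*(\check T)_{\mathbb Q}$. We allow filtrations with rational weights, and put
$$\deg\lambda=\sum_j j\deg\mathrm{gr}_jV_E.$$

Over a Borel subalgebra, the canonical map $\check J\to\check G$ lands in the Borel subgroup and induces the tautological map to $\check T$. This is clear at regular semisimple elements and follows everywhere by density. Hence $\check J$ preserves every filtration, and translations act on filtrations.

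The rational character $\bigotimes_j\det(\mathrm{gr}_jV)^j$ therefore restricts to $\check J$. Choose a Borel inside the parabolic, containing $\phi$, at the geometric generic point of $C$. This shows that over $C$ the character is $\check J\to\check T$ followed by $(\lambda_C,\cdot)$, for a conjugate $\lambda_C\in X_*(\check T)_{\mathbb Q}$ of $\lambda$.

Let $\bar\lambda$ be the orthogonal projection of $\lambda_C$ to $\mathfrak a$. For $\beta\in\check{\mathcal T}_a$ we obtain
$$\deg(\beta\cdot\lambda)=\deg\lambda+(\bar\lambda,\xi(\beta)),\qquad \xi(\beta):=\frac{\deg(\beta_{\check T}|_C)}{\deg(C/X)}\in\mathfrak a.\tag{3.1}$$
By taking norms, we see that the values $\xi(\beta)$ include the full lattice
$$\Lambda=\Big\{\deg(C/X)^{-1}\sum_{w\in W_C}w\mu\ :\ \mu\in X_*(\check T)\Big\}\subset\mathfrak a.$$
For $\xi\in\mathfrak a$ put
$$F_\xi(\lambda)=2\deg\lambda+2(\bar\lambda,\xi)-|\lambda|^2.$$

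**Lemma 3.1.** *Each $E\in\mathcal M_a$ has a unique filtration $\lambda_\xi(E)$ maximizing $F_\xi$. The maximum $m_\xi(E)=|\lambda_\xi(E)|^2$ defines a $\Theta$-stratification, and the open sets $\{m_\xi\le c\}$ are quasi-compact. Moreover $(\lambda_\xi)_C=v+\mathrm{pr}(\xi)$, where $v$ lies in a fixed lattice and $\mathrm{pr}$ is the orthogonal projection to the center of a Levi subgroup containing $\check T$.*

*Proof.* For $\xi=0$ this is the usual stratification. By (3.1), for $\xi\in\Lambda$ it is a translate of the usual one.

In general, choose $n$ with $n\xi\in\Lambda$. Choose a cyclic cover $X'\to X$ of degree $n$, totally ramified at a point over which $C\to X$ is étale. Then $C\times_XX'$ is irreducible, so $\mathfrak a$ and $\Lambda$ do not change. Degrees of filtrations are multiplied by $n$.

The function $F_{n\xi}$ on $X'$ is Galois invariant. So the maximizing filtration of a pulled-back bundle is invariant and descends to $X$. The same holds in families, because a stratum embeds in the stack. Thus the stratification for $n\xi$ on $X'$ pulls back to the required one.

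Quasi-compactness follows from $|\sqrt{m_\xi}-\sqrt{m_0}|\le|\xi|$. The last formula is the critical point equation when the parabolic reduction is fixed; $v$ is the slope of the graded bundle. ∎

A suitable multiple of any $\mu\in\mathfrak a$ defines a homomorphism $\mathbb G_m\to\check J$ over a dense open subset of $X$. So $\mu$ gives a filtration $\mu_E$ on every $E$, with $\overline{\mu_E}=\mu$. The degree of $\mu_E$ does not decrease under specialization, because the limiting filtration is the saturation of the flat limit.

**Lemma 3.2.** *For $\xi,\xi',\mu\in\mathfrak a$,*
$$|\lambda_\xi-\lambda_{\xi'}|^2\le(\bar\lambda_\xi-\bar\lambda_{\xi'},\xi-\xi'),\qquad (\bar\lambda_\xi,\mu)\ge\deg\mu_E+(\xi,\mu).$$
*The difference is taken in a torus splitting both filtrations over $k(X)$. In particular $|\lambda_\xi-\lambda_{\xi'}|\le|\xi-\xi'|$.*

*Proof.* Two parabolics over $k(X)$ contain a common split maximal torus. We may choose it to contain the cocharacters coming from $\mathfrak a$, since these lie in both parabolics. The cocharacters of this torus that are compatible with $\phi$ form a convex cone, and $\lambda\mapsto\bar\lambda$ is linear on it.

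Choose an eigenbasis of the generic fiber of $V_E$. The degree of the subbundle spanned by a subset of the basis is a supermodular function of the subset. Its Lovász extension is $\deg\lambda$, which is therefore concave. Hence
$$F_\xi(\lambda_\xi)-F_\xi(\lambda_{\xi'})\ge|\lambda_\xi-\lambda_{\xi'}|^2.$$
Adding the same inequality with $\xi,\xi'$ exchanged gives the first claim.

For the second, use $\deg(\lambda_\xi+s\mu_E)\ge\deg\lambda_\xi+s\deg\mu_E$ in the inequality $F_\xi(\lambda_\xi+s\mu_E)\le F_\xi(\lambda_\xi)$, and let $s\to0^+$. ∎

### 3.2. Comparison with the semistable locus

Let $\Sigma\subset X$ be finite. We call a vector bundle on $\mathcal M$ *admissible* if it has the form
$$\mathcal G=\bigotimes_{j=1}^m\textstyle\bigwedge^{i_j}\big(\check{\mathfrak g}^{der}_E|_{y_j}\big),\qquad y_j\in\Sigma,\quad m<l.$$
The points $y_j$ may repeat. Such a bundle is self-dual, and it is equivariant for translations by torsors trivialized over $\Sigma$.

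**Proposition 3.3.** *Let $A$ be a line bundle on $\mathcal M_a^\nu$, isomorphic to its translates. Suppose that its weight on each filtration $\lambda$ is $-(\bar\lambda,\omega)$, for a fixed $\omega\in\mathfrak a$. Then for admissible $\mathcal G$,*
$$\dim H^i(\mathcal M_a^\nu,A\otimes\mathcal G)\le\dim H^i(\mathcal M_a^{\nu,ss},A\otimes\mathcal G).$$
*In particular, the left side vanishes for $i>D$.*

*Proof.* If $\omega$ is not orthogonal to the center, the center acts nontrivially and both sides vanish. So assume that it is orthogonal.

Choose a central $\xi_0$ such that $\deg\mu_E+(\mu,\xi_0)=0$ for all central $\mu$. For $t\in\mathbb Q$, write $F_t,\lambda_t,m_t$ for the data attached to $\xi_0+t\omega$, and put $U_t=\{m_t=0\}$. Then $U_0$ is the semistable locus, and every $\lambda_t$ is orthogonal to the center.

Let $\eta(\lambda)$ be the sum of the positive weights of $\lambda$ on $\check{\mathfrak g}$. By Riemann–Roch, the tangent complex at a graded point has class $l[\check{\mathfrak g}]$, up to weight zero. The weights of $\mathcal G$ are at most $m\,\eta(\lambda)<l\,\eta(\lambda)$. So Lemma A.1(2) gives:

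> (3.2) A $\Theta$-stratum with $\lambda$ noncentral and $(\bar\lambda,\omega)\ge0$ carries no local cohomology of $A\otimes\mathcal G$.

This settles the case $\omega=0$. Assume $\omega\neq0$.

*Step 1: minimizing over $t$.* Put $\varphi_E(t)=(\bar\lambda_t(E),\omega)$. By Lemma 3.2 this function is nondecreasing and Lipschitz, and it tends to $\pm\infty$. The zero set of its extension to $\mathbb R$ is a nonempty compact interval $I_E$.

By Lemma 3.1, $(\lambda_t)_C=v+tv'$ and $\varphi_E(t)=(v+tv',v')$, with $v$ in a fixed lattice and $v'$ in a fixed finite set. Approach an endpoint of $I_E$ from outside. Along a subsequence, $v$ and $v'\neq0$ are constant. So the endpoints lie in $\frac1N\mathbb Z$, with $N$ independent of $E$. For $t\in\frac1N\mathbb Z$, all values of $m_t$ lie in a fixed set $\frac1{N'}\mathbb Z$.

We have $F_{t'}(\lambda_t)=m_t+2(t'-t)\varphi_E(t)$. Together with uniqueness of the maximizer, this shows that $f(E)=\min_tm_t(E)$ is attained exactly at the rational points of $I_E$. It also shows that $\lambda_t(E)$ is the same at all of them. The values of $f$ are discrete, and the sets $\{f\le c\}=\bigcup_t\{m_t\le c\}$ are open.

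*Step 2: removing $\{f>0\}$.* Let $c>0$. Consider a finite intersection of the open sets $\{m_t\le c\}$. In it, $\{f=c\}$ is given by the conditions $m_t=c$ and $\varphi_E(t)=0$, for any one of the indices $t$, or equivalently for all of them. The corresponding filtrations coincide. So this locus is stable under passing to the associated graded, and it is a $\Theta$-stratum to which (3.2) applies.

By Čech descent, $\{f=c\}\subset\{f\le c\}$ carries no local cohomology. We may therefore replace $\mathcal M_a^\nu$ by $\bigcup_tU_t$.

*Step 3: crossing walls.* Choose a rational $0<\varepsilon<1/N$ with $(2\varepsilon|\omega|)^2<1/N'$. For $s\in\frac1N\mathbb Z$, the Lipschitz bound gives
$$U_s=\{m_{s+\varepsilon}\le\varepsilon^2|\omega|^2\}.$$
So $U_s\setminus U_{s+\varepsilon}$ is a union of strata for $s+\varepsilon$. On them $\varphi_E(s+\varepsilon)\ge\varphi_E(s)=0$, so (3.2) applies.

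This locus consists of the points with $f=0$ and $\max I_E=s$. Adding these loci for decreasing $s$ gives, for each integer $n$,
$$R\Gamma\Big(\bigcup_{t\le n}U_t,A\otimes\mathcal G\Big)=R\Gamma(U_n,A\otimes\mathcal G).$$
Hence $R\Gamma(\mathcal M_a^\nu,A\otimes\mathcal G)=R\lim_nR\Gamma(U_n,A\otimes\mathcal G)$.

For sufficiently divisible $n$, the open set $U_n$ is a translate of $U_0$. So each $H^i$ is the limit of a tower of spaces isomorphic to the finite-dimensional space $H^i(U_0,A\otimes\mathcal G)$. The last assertion follows from Proposition 2.1(2). ∎

## 4. The Poincaré line bundle

### 4.1. The construction in large degree

By [CZ, Theorem 1.2.1 and §3], over $H^0$ there is a biextension $\mathcal P^0$ of $\mathcal T\times\check{\mathcal T}$ which makes them dual Picard stacks. Its pullback along the norm is $(\mathcal F,\beta)\mapsto\langle\mathcal F,\beta_{\check T}\rangle$.

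**Lemma 4.1.** *Let $\mathcal Y$ be a fiber product over $H$ of copies of $\mathcal T$, $\check{\mathcal T}$, $\widetilde X^{un}$ and at most one copy of $\mathcal M$, or a smooth stack with connected fibers over such a product. Then $\operatorname{Pic}\mathcal Y\to\operatorname{Pic}(\mathcal Y|_{H^0})$ is injective. For $\mathcal Y=\mathcal T\times_H\mathcal M$ it is bijective.*

*Proof.* The stack $\mathcal Y$ is normal and flat over $H$. By Lemma B.1, on each component the preimage of an irreducible hypersurface of $H$ is an integral divisor. This divisor is principal, which proves injectivity.

Over the open set $H^\star$ of Lemma B.1, each component of $\mathcal T\times_H\mathcal M$ is smooth of finite type, so a line bundle extends there. It then extends over $H^\heartsuit$, across codimension two in a smooth stack.

What remains has codimension at least four in a local complete intersection. The local rings there are parafactorial [SGA2, XI 3.13], so the bundle extends uniquely. ∎

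Let $\mathcal P$ be the extension of $\mathcal P^0$. By the same uniqueness, it agrees with the bundle of [Li] where that is defined. We write $\mathcal P(\alpha,\beta)=\mathcal P(\alpha,\beta\cdot\epsilon)$.

**Proposition 4.2.**

1. *$\mathcal P$ is multiplicative in $\alpha$, and $\mathcal P(\alpha,\beta E)\simeq\mathcal P(\alpha,E)\otimes\mathcal P(\alpha,\beta)$.*
2. *$\mathcal P(AJ(\tilde x,\mu),E)\simeq\mu(E_{\tilde x})$, and $\mathcal P(\alpha,\beta)^{|W|}\simeq\langle\alpha_T,\beta_{\check T}\rangle$.*
3. *On $\mathcal M^\nu$, the group $Z(G)$ acts on $\mathcal P$ by $\nu\in\pi_1(\check G)=X^*(Z(G))$.*
4. *The weight of $\mathcal P_\alpha$ on a filtration is $-(\bar\lambda,\omega_\alpha)$. Here $\alpha\mapsto\omega_\alpha$ is a homomorphism with finite kernel from $\pi_0(\mathcal T_a)$ to a lattice in $\mathfrak a$.*

*Proof.* Parts (1)–(3) hold over $H^0$, and hence everywhere by Lemma 4.1. The isomorphisms are unique up to a constant on each component, because units come from $H$.

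For (4), the inner product gives an isogeny $\iota:\check T\to T$. Choose a $W$-equivariant $\iota':T\to\check T$, divisible by $|W|$, with $\iota\iota'=n>0$. It maps $J$ into $\check J$ and so induces $\psi:\mathcal T\to\check{\mathcal T}$.

The line bundle $\mathcal D(E)=\det R\Gamma(X,V_E)$ has weight $\deg\lambda$. Since $\pi_*\mathcal O$ is a sum of powers of $L$, we have $\mathcal D^{|W|}\simeq\det R\Gamma(\widetilde X,\pi^*V_E)$.

For $E=\beta\epsilon$, the bundle $\pi^*E$ has a Borel reduction whose $\check T$-torsor is $\beta_{\check T}$ times a fixed torsor. So over $H^0$, modulo line bundles from $\mathcal T$,
$$\big(\mathcal D(\psi(\alpha)E)\otimes\mathcal D(E)^{-1}\big)^{|W|}\simeq\langle\iota\iota'\alpha_T,\beta_{\check T}\rangle\simeq\mathcal P(\alpha,E)^{n|W|}.$$
By Lemma 4.1 the outer terms agree over all of $H$. Comparing weights by (3.1) gives $\omega_\alpha=-\xi(\psi\alpha)/n$.

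If $\omega_\alpha=0$, then $\alpha_T$ has multidegree zero, so $|W|\alpha=Nm(\alpha_T)$ lies in the identity component. That component is divisible, so the component of $\alpha$ contains a $|W|$-torsion point. There are finitely many such points, because multiplication by $|W|$ on $J$ has constructible kernel and cokernel. ∎

### 4.2. Cohomology of the Poincaré line bundle

Fix $\nu$ and an admissible $\mathcal G$. Put
$$\Psi(\mathcal G)=p_{1+}\big(\mathcal P^{-1}\otimes\mathcal G|_{\mathcal M^\nu}\big)\in\mathrm{QCoh}(\mathcal T).$$
This complex lies in degrees $\le0$. The dual of its fiber at $\alpha$ is $R\Gamma(\mathcal M_a^\nu,\mathcal P_\alpha\otimes\mathcal G)$. By Proposition 3.3, *all its fibers lie in degrees $[-D,0]$*.

Let $\mathcal E_\nu$ be the summand of $e_*\mathcal O_H$ of weight $-\nu$. The trivialization of $\mathcal P$ along $e$ gives a map $\Psi(\mathcal O)\to\mathcal E_\nu$. Over $H^0$ it is an isomorphism, by Mumford's computation for abelian schemes.

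Where $\widetilde X$ is unramified over $\Sigma$, decomposing into weight spaces gives, étale locally on $H$,
$$\mathcal G\simeq\bigoplus\mathcal P_\sigma,\qquad \sigma=\sum_jAJ(\tilde y_j,\mu_j).\tag{4.1}$$
There $\Psi(\mathcal G)$ is a sum of translates of $\Psi(\mathcal O)$.

Call a point of $\mathcal T$ over $a$ *special* if its closure in the geometric fiber has finite image under $\alpha\mapsto\alpha_T|_C$. By Lemma B.2, a special point has codimension at least $D+s(a)$, where:

- $s(a)\ge l-2g+2$ if $a\notin H^\heartsuit$;
- $s(a)=\dim\mathfrak a-z$ if $a\in H^\heartsuit$ is unramified over $\Sigma$;
- $s(a)=\dim\mathfrak a-z+1$ for the remaining $a\in H^\heartsuit$.

**Lemma 4.3.** *Every point of $\operatorname{supp}\Psi(\mathcal G)$ is special.*

*Proof.* Work over an uncountable field. By Proposition 3.3, the support in $\mathcal T_a$ is contained in the closed set where some $N=H^i(\mathcal M^{\nu,ss}_a,\mathcal P_\alpha\otimes\mathcal G)$ is nonzero. It suffices to show that $\alpha_T|_C$ takes only countably many values on this set.

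Let $B$ be the connected group of multidegree zero line bundles on $\widetilde X_a$, trivialized on a nonempty finite subscheme containing $\pi^{-1}\Sigma$. For $\mu\in X_*(\check T)$, it acts on the semistable locus and on $\mathcal G$ through $b\mapsto Nm(\mu_*b)$.

Proposition 4.2(1) gives $N\otimes\mathcal O_B\simeq N\otimes\mathcal P(\alpha,\cdot)|_B$. Taking determinants, we see that the last line bundle is torsion. By Proposition 4.2(2), so is $b\mapsto\langle\mu(\alpha_T),b\rangle$.

Represent $\mu(\alpha_T)$ by a Cartier divisor supported at smooth points of $\widetilde X_{red}$. The pairing is then a tensor product of fibers of $b$. It equals the pairing on the normalization of $\widetilde X_{red}$, raised to the common multiplicity of the components.

The group $B$ is an extension of the Jacobian of this normalization by an affine group. So the pullback map on Picard groups has finitely generated kernel. By autoduality of the Jacobian, $\mu(\alpha_T)|_C$ lies in a countable set. ∎

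**Lemma 4.4.** *For elliptic $a$, the set of $\alpha\in\mathbf T_a$ with $H^0(\mathcal M^\nu_a,\mathcal P_\alpha)\ne0$ has dimension zero.*

*Proof.* Translating by an Abel–Jacobi point, we may take $\nu=0$. The fiber is reduced by Proposition 2.1, and it is connected by Zariski's connectedness theorem.

If there is a nonzero section, the center acts trivially, so $\omega_\alpha=0$. Then $\mathcal P_\alpha$ is numerically trivial by Proposition 4.2(4), and hence trivial. So our set is the kernel of a homomorphism. It suffices to prove that the differential
$$\kappa:\operatorname{Lie}\mathbf T_a\to H^1(\mathcal M^0_a,\mathcal O)$$
is injective.

Over $H^{ell}$ the moduli space has quotient singularities, and the complement of its regular locus has codimension at least two. So its relative dualizing sheaf is the pullback of $(\det\operatorname{Lie}\check{\mathbf T})^{-1}$. The $D$-fold cup product of $\kappa$, followed by the trace, gives a map
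$$\det\operatorname{Lie}\mathbf T\to\det\operatorname{Lie}\check{\mathbf T}.$$
Both Lie algebras are $H^1(\widetilde X,\mathfrak t\otimes\mathcal O)^W$, so this map is a function. It extends to $H$ by Lemma B.1.

Over $H^0$ the function is nonzero, and it depends only on the abstract $W$-cover. So it is invariant under scaling, and is a nonzero constant. Hence $\kappa$ is injective at every elliptic point. ∎

We shall use the following observation. Let $R$ be a discrete valuation ring over $H^\heartsuit$, with fraction field $K$ and algebraically closed residue field. Let $\alpha\in\mathcal T(R)$, and let $s$ trivialize $\alpha$ on $(X\setminus\Sigma)_K$. Each component $C$ of the special cameral curve gives a valuation $v_C(s)\in X_*(T)$, and $v_{wC}=wv_C$.

> (4.2) If all $v_C(s)$ are equal, then $s$ extends over $(X\setminus\Sigma)_R$ after multiplication by an element of $Z(G)(K)$. Over $H^{ell}$ they are always equal.

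Indeed, the common value is central, so we can make it zero. Then $s$ is a section of the affine morphism $\alpha\to X_R$ at all codimension one points of $(X\setminus\Sigma)_R$, so it extends. Over $H^{ell}$, the vector $v_C$ is $W_C$-invariant and therefore central.

**Proposition 4.5.**

1. *$\Psi(\mathcal G)$ is a sheaf, and its associated points lie over the generic point of $H$.*
2. *Over $H^\heartsuit$, every $\alpha\in\operatorname{supp}\Psi(\mathcal G)$ is trivial on $X\setminus\Sigma$.*

*Proof.* (1) All points of the support have codimension at least $D$. By Lemma 2.2(1), $\Psi(\mathcal G)$ is a sheaf and its associated points have codimension exactly $D$.

At such a point $s(a)=0$, so $a$ is elliptic and unramified over $\Sigma$. By (4.1) we may take $\mathcal G=\mathcal O$. Over $H^{ell}$ the sheaf is coherent, and its support is quasi-finite by Lemma 4.4. A point of codimension $D$ in that support must therefore lie over the generic point.

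(2) Work on a small affine étale chart $\operatorname{Spec}B$ at a point $\mathfrak p$ of the support. Choose sections $\tilde z$ of $\widetilde X^{un}$ away from $\Sigma$, one through each component of $\widetilde X_a$. Consider the finitely many $\check J$-torsors
$$\beta=AJ(\tilde z,\mu)-AJ(\tilde z',\mu),$$
with $\mu$ in a basis of $X_*(\check T)$. They are trivialized over $\Sigma$. Trivialize the line bundles $\mathcal P(\alpha,\beta)$ on the chart. Translation by $\beta$ then defines an automorphism $u_\beta$ of $\Psi(\mathcal G)$.

By (1), $\Psi(\mathcal G)$ embeds in its generic part. On that part the $u_\beta$ are diagonal with respect to (4.1). So the algebra $B'\subset\operatorname{End}\Psi(\mathcal G)$ generated by $B$ and the $u_\beta^{\pm1}$ is commutative, and its generic points come from the summands of (4.1).

Since a $B'$-module has nonzero derived fiber at $\mathfrak p$, some point of $\operatorname{Spec}B'$ lies over $\mathfrak p$. Join it to a generic point by a discrete valuation ring $R$. After extending $R$, we obtain $\alpha\in\mathcal T(R)$ specializing to $\mathfrak p$, with $\alpha_K\simeq\sum AJ(\tilde y_j,\mu_j)$. The eigenvalues of the $u_\beta$ on this summand are units. Let $s$ be the resulting trivialization of $\alpha_K$ away from $\Sigma$.

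The eigenvalue of $u_\beta$ compares the chosen trivialization of $\mathcal P(\alpha,\beta)$ with
$$\mathcal P(\alpha_K,\beta)\simeq\bigotimes_j\mu_j(\beta_{\check T})_{\tilde y_j}\simeq K.$$
As $\beta$ varies in the identity component, the first isomorphism is determined by its value at $\beta=0$. So its $|W|$-th power is the standard isomorphism for Deligne pairings. Now
$$\langle\alpha_T,\beta_{\check T}\rangle=\big(\mu(\alpha_T)_{\tilde z}\otimes\mu(\alpha_T)_{\tilde z'}^{-1}\big)^{|W|},$$
and the corresponding generator is $\big(\mu(s)(\tilde z)/\mu(s)(\tilde z')\big)^{|W|}$.

Since the eigenvalues are units, all $v_C(s)$ are equal. We conclude by (4.2). ∎

**Theorem 4.6.** *If $l>2g$, then $p_{1+}\mathcal P^{-1}\simeq e_*\mathcal O_H$ on all of $\mathcal T$.*

*Proof.* Let $N$ be the fiber of $\Psi(\mathcal O)\to\mathcal E_\nu$. It lies in degrees $\le1$, and its fibers lie in degrees $\ge-D$. Its support consists of special points.

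Suppose $N\neq0$, and choose $\mathfrak p\in\operatorname{supp}N$ of minimal codimension $c$. Lemma 2.2 gives $c\le D+1$, so $\mathfrak p$ lies over $H^\heartsuit$. Proposition 4.5(2), with $\Sigma=\emptyset$, gives $\mathfrak p=e(a)$. Thus $a$ has codimension at most one, and it is elliptic by Lemma B.1.

Over $H^{ell}$ the unit of $\mathbf T$ is closed and both sheaves are coherent. The map between them is surjective by Nakayama's lemma, because the section $1$ is nonzero on each fiber. So $N$ lies in degrees $\le0$ near $\mathfrak p$, and $c\le D$. Then $a$ is the generic point, where $N=0$. This is a contradiction.

Summing over $\nu$ gives the theorem. ∎

### 4.3. Line bundles of small degree

We now assume only $(*)$. Let $\Sigma$ be a reduced divisor, put $L'=L(2\Sigma)$, and mark the objects for $L'$ with a prime. There are natural maps $H\subset H'$, $\mathcal M\to\mathcal M'$ and $J'|_H\to J$. The last is an isomorphism away from $\Sigma$.

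**Lemma 4.7.** *The map $q:\mathcal T'|_H\to\mathcal T$ is a torsor under a smooth affine group scheme with connected fibers of dimension $D'-D$. If $l>2g$, then on $\mathcal T'\times_{H'}\mathcal M^\nu$ the bundles $\mathcal P'$ and $q^*\mathcal P$ differ by a line bundle from $\mathcal T'|_H$.*

*Proof.* By formal gluing, the group is $\prod_{y\in\Sigma}J(\widehat{\mathcal O}_y)/J'(\widehat{\mathcal O}_y)$. The fiber $J'_y$ is the product of $Z(G)$ and a unipotent group, and its image in $J_y$ is $Z(G)$. On Lie algebras the map is $\bigoplus L'^{1-d_i}\to\bigoplus L^{1-d_i}$. Using the exponential, we see that each factor is an extension of $J_y/Z(G)$ by a vector group. The group $J_y/Z(G)$ is the regular centralizer of $G_{ad}$, so it is affine and connected.

Over $a\in H^0$, every point of $\mathcal T'_a$ is a sum of Abel–Jacobi points. At these the two bundles agree on $\mathcal M^\nu_a$, by Proposition 4.2(2). The seesaw principle gives the second claim over $H^0$, and Lemma 4.1 gives it over $H$. ∎

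Enlarge $k$ to an uncountable field. Choose disjoint reduced divisors $\Sigma'$ and $\Sigma$, in that order, and put
$$L_1=L(2\Sigma),\qquad L_2=L(2\Sigma+2\Sigma'),\qquad L_3=L(2\Sigma').$$
The number $\rho=D_2-D_1$ depends only on $\Sigma'$. We require that $l_1,l_3>2g$ and that
$$l_1-2g+2>\rho+1.$$
We also take $\Sigma$ very general, so that no positive power of $L_1$ is given by a divisor supported on $\Sigma$.

Restrict everything to $H_1$, and let $q:\mathcal T_2\to\mathcal T_1$. Twist $\mathcal P_2$ as in Lemma 4.7, so that it restricts to $q^*\mathcal P_1$ on $\mathcal M_1^\nu$. The twisted bundle is still multiplicative, compatibly with this restriction.

For a perfect complex $\mathcal G$ on $\mathcal M_2^\nu$, the dual of restriction on cohomology gives a natural map
$$\theta:\Psi_1(\mathcal G)\to q_*\Psi_2(\mathcal G).$$

**Proposition 4.8.** *If $\mathcal G$ is admissible for $(L_1,\Sigma)$, then $\theta$ is an isomorphism.*

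*Proof.* For $\mathcal G=\mathcal O$ this follows from Theorem 4.6, since both identifications are induced by the section $1$. By (4.1) it then holds wherever $\Sigma$ is unramified.

Let $N$ be the fiber of $\theta$. It lies in degrees $\le1$, because $q$ is affine. The curve $C$ is the same for $L_1$ and $L_2$, so $\operatorname{supp}N$ consists of special points of $\mathcal T_1$.

*Step 1: amplitude.* Apply Lemma 2.2(1) on the fibers of $q$. It shows that the fibers of $q_*\Psi_2(\mathcal G)$ lie in degrees $\ge-D_2$. We improve this to $-D_1$ over $H_1^\heartsuit$.

Each root $\gamma$ defines a nonzero section of $L_1$ on $C$. By the choice of $\Sigma$, this section has a zero away from $\Sigma$, and such a zero also lies on $s_\gamma C$. So $\widetilde X_1\setminus\pi^{-1}\Sigma$ is connected and reduced. Hence $J_1(X\setminus\Sigma)/Z(G)$ is countable.

It follows that a fiber of $q$ contains only countably many torsors that are trivial away from $\Sigma$. This holds over every extension field. By Proposition 4.5(2), $\operatorname{supp}\Psi_2(\mathcal G)$ meets that fiber in closed points only. These have codimension $\rho$, so Lemma 2.2(1) gives the bound $\rho-D_2=-D_1$.

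Suppose $N\ne0$, and take a point of minimal codimension $c$ in its support. Then $c\le D_1+\rho+1$, so $a\in H_1^\heartsuit$. The improved bound now gives $c\le D_1+1$, so $s(a)\le1$. Since $\Sigma$ must be ramified, $a$ is elliptic. It therefore suffices to work over $H_1^{ell}$, where $\Psi_1(\mathcal G)$ and $\Psi_2(\mathcal G)$ are perfect.

*Step 2: the support of $\Psi_2(\mathcal G)$ is finite over $\mathcal T_1$.* It is quasi-finite by Step 1. Its generic points have codimension at most $D_2$, so their images have codimension at most $D_1$. Thus $s(a)=0$ there, and (4.1) identifies them with generic sums of Abel–Jacobi points over $\Sigma$.

Let $\alpha\in\mathcal T_1(R)$ be generically the image of such a point. By (4.2), its trivialization extends over $(X\setminus\Sigma)_R$, and in particular near $\Sigma'$. This lifts $\alpha$ to $\mathcal T_2(R)$. The valuative criterion gives finiteness.

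*Step 3: a retraction.* The relative dualizing sheaves are trivial, as they are so on the regular locus. Serre duality on the proper Deligne–Mumford stacks gives
$$\Psi_i(\mathcal G)=p_{1*}(\mathcal P_i^{-1}\otimes\mathcal G)[D_i].$$
Restriction therefore gives a map
$$\Psi_2(\mathcal G)\to q^*\Psi_1(\mathcal G)[\rho]\simeq q^!\Psi_1(\mathcal G),$$
where we use a translation-invariant volume form on the fibers of $q$. By Step 2 it corresponds to a map $\theta':q_*\Psi_2(\mathcal G)\to\Psi_1(\mathcal G)$.

Up to inversion on $\mathcal T_1$, the map $\theta'$ is the Grothendieck dual of $\theta$. So for $\mathcal G=\mathcal O$ it is invertible, and $\theta'\theta$ is a unit $u$ on $H_1^{ell}$. By (4.1), $\theta'\theta=u$ generically for every admissible $\mathcal G$. By Proposition 4.5(1), this equality holds everywhere.

Thus $N[1]$ is a summand of $q_*\Psi_2(\mathcal G)$, with fibers in degrees $[-D_1,0]$. The generic points of its support have codimension at most $D_1$, so $s(a)=0$ there. But then $\Sigma$ is unramified and $N$ vanishes. ∎

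The central part of the Higgs field splits off as a factor of both $\mathcal M$ and $H$, and does not affect the fibers. We now set it to zero.

The derived stack $\mathcal M$ is then the derived zero locus in $\mathcal M_1$ of $\phi|_{2\Sigma}$. Pushforward to $\mathcal M_1$ preserves perfect complexes. By $(*)$ the derived Hitchin base is the smooth scheme $H$, and $H=H_1\times_{H_2}H_3$ as a derived intersection. So the construction of $p_+$ in §2.3 applies to $\mathcal M\to H$.

**Corollary 4.9.** *Let $L'$ be as in Lemma 4.7, of degree $>2g$. Then $p_{1+}(\mathcal P'^{-1}|_{\mathcal T'_a\times\mathcal M^\nu_a})$ is the pushforward of a line bundle on the preimage of $BZ(G)\subset\mathcal T_a$.*

*Proof.* The assertion is unaffected by extending $k$. By Lemma 4.7 and smooth descent, it is also unaffected by enlarging $L'$. So it suffices to prove it for $L'=L_1$.

The section $\phi|_{2\Sigma}$ takes values in a bundle filtered by $2\deg\Sigma$ bundles of the form $\check{\mathfrak g}^{der}_E|_y$. Since $l>0$, we have $2\deg\Sigma<l_1$. So the dual Koszul complex has a finite filtration by shifts of admissible bundles, and $\theta$ is an isomorphism for it.

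The zero loci of this section in $\mathcal M_1$ and in $\mathcal M_2|_{H_1}$ are $\mathcal M$ and $\mathcal M_3|_H$. By transitivity of left adjoints, our isomorphism is obtained by applying the left adjoint of restriction along $H\subset H_1$ to the map
$$p_{1+}(\mathcal P_1^{-1}|_{\mathcal M^\nu})\to q_*p_{1+}(\mathcal P_2^{-1}|_{\mathcal M_3^\nu|_H}).$$
That adjoint is a twist and shift of pushforward, so it is conservative. Hence the displayed map is an isomorphism.

By Theorem 4.6 for $L_3$ and Lemma 4.7, the last $p_{1+}$ is a line bundle on the preimage of $BZ(G)\subset\mathcal T_3$. Since $\mathcal T_2=\mathcal T_1\times_{\mathcal T}\mathcal T_3$, the map $q$ identifies this with the preimage of $BZ(G)\subset\mathcal T$ in $\mathcal T_1$. Now restrict to $a$. ∎

We can now define $\mathcal P$ for $l\le2g$, over the original field. Take any disjoint $\Sigma,\Sigma'$ with $l_1,l_3>2g$. The corollary shows that $\mathcal M_a^\nu$ is nonempty. Choose a point in it, and rigidify all line bundles there.

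By Theorem 4.6, the rigidified Picard stacks of the $\mathcal M^\nu_{i,a}$ are sheaves of groups. By Lemma 4.7, the homomorphisms to them from the $\mathbf T_{i,a}$ are compatible. The sequence
$$0\to\mathbf T_{2,a}\to\mathbf T_{1,a}\oplus\mathbf T_{3,a}\to\mathbf T_a\to0$$
is exact, so it presents $\mathbf T_a$ as a homotopy pushout. We obtain a homomorphism from $\mathbf T_a$ to the rigidified Picard stack of the derived stack $\mathcal M_a^\nu$. This is a multiplicative line bundle on $\mathbf T_a\times\mathcal M_a^\nu$.

Pull it back to $\mathcal T_a$ and tensor with $\alpha\mapsto\mu(\alpha_T)_{\tilde z}$, where $\mu\in X^*(T)$ lifts $\nu$ and $\tilde z\in\widetilde X_a$. This is $\mathcal P$ on $\mathcal T_a\times\mathcal M_a^\nu$.

For every $\alpha$, the bundle $\mathcal P_\alpha$ is the restriction of $\mathcal P'_{\alpha'}$, for any large $L'$ and any lift $\alpha'$. The normalizations do not affect the theorems.

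By Corollary 4.9 and smooth descent, the $\nu$-part of $p_{1+}\mathcal P^{-1}$ is the line bundle of weight $-\nu$ on $BZ(G)$. So for every $L$ satisfying $(*)$,
$$p_{1+}\mathcal P^{-1}\simeq e_*(k)\quad\text{on }\mathcal T_a.\tag{4.3}$$

*Proof of Theorem 1.1.* The substack $BZ(G)\subset\mathcal T_a$ is regularly embedded of codimension $D$, with trivial normal bundle. Dualizing (4.3), we see that $\mathcal M_a^\nu$ contributes the character $\nu$ in degree $D$. The weights are distinct, so the product over $\nu$ equals the sum. That sum is $e_*(k)[-D]$. ∎

### 4.4. The Fourier–Mukai functor

An object $F$ of $\mathrm{QCoh}(\mathcal T_a)$ is a collection of objects $F_c$ on the components $c$ of $\mathcal T_a$, and $\Phi F=\prod_c\Phi F_c$.

**Lemma 4.10.** *The map $\bigoplus_c\Phi F_c\to\prod_c\Phi F_c$ is an isomorphism.*

*Proof.* First let $l>2g$. Choose an orthogonal basis $\mu_i$ of $\mathfrak a$. Divide the components into finitely many sets according to the orthant containing $\omega_c$. Treating each set separately, we may assume $\omega_c=\sum x_i\mu_i$ with all $x_i\ge0$.

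Let $U\subset\mathcal M_a$ be a quasi-compact open set. Its closure has finitely many generic points, so the degrees of the filtrations $(\mu_i)_E$ are bounded below on it. By Lemma 3.2 there is a $\xi$ with $(\bar\lambda_\xi,\mu_i)\ge1$ on this closure, for all $i$.

Choose a truncation $U'\supset U$ for $m_\xi$, and let $Z$ be the schematic closure of $U$ in $U'$. Then $Z$ is a finite union of $\Theta$-strata, and on each of them $\mathcal P_\alpha$ has weight at most $-\sum x_i$. By Lemma A.1(1) and Proposition 4.2(4), for each perfect complex $A$ on $Z$,
$$R\Gamma(Z,A\otimes\mathcal P_\alpha)=0\quad\text{for $\alpha$ outside finitely many components.}\tag{4.4}$$
Perfect complexes compactly generate $\mathrm{QCoh}(Z)$. So the sum and the product of the $\Phi F_c|_Z$ agree.

Let $Q_U$ be the cone of the map from the sum to the product, formed in $\mathrm{QCoh}(U)$. The transition map from $Q_{U'}$ to the pushforward of $Q_U$ factors through $Q_Z=0$. The cone on $\mathcal M_a$ is the limit of the pushforwards of the $Q_U$, so it vanishes.

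For general $L$, take the derived pullbacks of $U\subset Z\subset U'$ along $\mathcal M_a\to\mathcal M_{1,a}$. The structure sheaf of $\mathcal M_a$ is the Koszul complex tensored with $k$ over the ring of functions on $H\times_{H_1}\{a\}$. So it is a colimit of shifts of a fixed perfect complex. Thus (4.4) holds on the pullback of $Z$ for pulled-back perfect complexes. These generate, and the same argument applies. ∎

*Proof of Theorem 1.2.* The left adjoint of $\Phi$ is $\Phi^L=p_{1+}(\mathcal P^{-1}\otimes p_2^*(-))$.

On objects supported on one component, base change shows that $\Phi^L\Phi$ has kernel $p_{12+}(\mathcal P_{13}^{-1}\otimes\mathcal P_{23})$. By multiplicativity and (4.3), this is the pullback of $e_*(k)$ under the difference map. That pullback is $\Delta_*\mathcal O$.

Since $\Phi^L$ preserves sums, Lemma 4.10 gives $\Phi^L\Phi\simeq\mathrm{id}$ on the whole category. The existence of such a natural isomorphism forces the counit to be invertible [J, A1.1.1]. ∎

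For a smooth cameral cover, the equivalence (1.1) sends $\epsilon_*k$ to $\mathcal O$, and $\mathcal O$ to a shift of $\epsilon_*k$. This cannot hold on every fiber.

**Proposition 4.11.** *Let $G$ be nonabelian, $l>2g$ and $a=0$. No equivalence (1.1) has these two properties.*

*Proof.* There is a nonzero map $\mathcal O\to\epsilon_*k$. So it suffices to show that $R\mathrm{Hom}(\epsilon_*k,\mathcal O)=0$ on the nilpotent cone.

Let $\mathbb G_m$ scale $\phi$ with weight two, so that $\epsilon$ is equivariant. As in §2.3, pullback from $B\mathbb G_m$ has a left adjoint. Hence the sum of the twists $\mathcal O\langle n\rangle$ is also their product, and
$$R\mathrm{Hom}(\epsilon_*k,\mathcal O)=\prod_nR\mathrm{Hom}^{\mathbb G_m}(\epsilon_*k,\mathcal O\langle n\rangle).$$
The nilpotent cone is the relative spectrum over $\mathrm{Bun}_{\check G}$ of a nonnegatively graded algebra $\mathcal A$. In graded modules, $\mathcal A=\lim_i\mathcal A/\mathcal A_{\ge i}$. Each of these quotients is filtered by sheaves on the zero section, which does not contain $\epsilon$. So every factor vanishes. ∎

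## Appendix A. Local cohomology along a $\Theta$-stratum

The following is Teleman's weight argument [Te], in the form needed for singular stacks.

**Lemma A.1.** *Let $U=[Y/GL_n]$, where $Y$ is quasi-projective with a linearized ample bundle. Let $\mathcal S\subset U$ be a connected $\Theta$-stratum with center $\mathcal Z$, and let $F$ be coherent.*

1. *$R\Gamma_{\mathcal S}(U,F\otimes A)=0$ for every line bundle $A$ whose weight on $\mathcal Z$ is below a bound depending only on $F$.*
2. *Let $U$ be a local complete intersection with tangent complex $\mathbb T$, and let $F$ be locally free. If all weights of $F|_{\mathcal Z}\otimes\det(\mathbb T|_{\mathcal Z}^{<0})$ are negative, then $R\Gamma_{\mathcal S}(U,F)=0$.*
3. *If $U$ lies over $H$, and $\mathcal Z$ has a good moduli space proper over $H$, then each $H^i_{\mathcal S}(U,F)$ is finite over $\mathcal O(H)$.*

*Proof.* By [HL, §1.4], $\mathcal S=[Y_+/Q]$ and $\mathcal Z=[Y_0/M]$. Here $Q=M\ltimes U^+$ is the parabolic of a cocharacter $\lambda$, the scheme $Y_0$ is open and closed in the fixed locus, and $\mathrm{pr}:Y_+\to Y_0$ is its attractor.

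Let $F'$ be coherent on $\mathcal S$. Then $R\Gamma(\mathcal S,F')$ has a finite filtration with quotients
$$R\Gamma\big(\mathcal Z,(\textstyle\bigwedge^i(\mathfrak u^+)^*\otimes\mathrm{pr}_*F')_0\big)[-i],$$
where the subscript means weight zero. The weights of $(\mathfrak u^+)^*$ and of $\mathrm{pr}_*\mathcal O$ are nonpositive. So these weight-zero sheaves are coherent, and they vanish if the fibers of $F'$ on $Y_0$ have negative weights.

The sheaves $\mathcal H^q_{\mathcal S}(F)$ are unions of extensions of such $F'$. We bound their weights near a point $y\in Y_0$.

The opposite unipotent group $U^-$ acts infinitesimally freely at $y$, since $GL_n\times^QY_+\to Y$ is a closed immersion. In a $\lambda$-invariant affine neighborhood of $y$, choose functions of positive weight whose differentials restrict to a basis of $(\mathfrak u^-)^*$. Let $Y'$ be their zero locus.

After inverting an invariant function, $U^-\times Y'\to Y$ is étale, and the preimage of $\mathcal S$ in $Y'$ is the attractor of $Y'$. The tangent complexes of $Y'$ and $U$ have the same class in negative weights.

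Embed $Y'$ equivariantly in a representation $\mathbb A$, with $y=0$. The local cohomology of $\mathcal O_{\mathbb A}$ along $\mathbb A^{\ge0}$ is a shift of
$$\mathcal O(\mathbb A^{\ge0})\otimes\operatorname{Sym}(\mathbb A^{<0})\otimes\det\mathbb A^{<0}.$$
Take a finite graded free resolution of $F|_{Y'}$ near $0$. It shows that the weights of $\mathcal H^q_{\mathcal S}(F)|_{Y'}$ are bounded above, and that each weight space is finite over the invariant functions.

Finitely many such charts suffice. This gives (1). It also shows that the quotient of $\mathcal H^q_{\mathcal S}(F)$ by a large coherent subsheaf has negative weights, which gives (3).

In case (2), $Y'$ is cut out near $0$ by a regular equivariant map to a representation $\mathbb B$. The Koszul resolution bounds the weights of the local cohomology of $\mathcal O_{Y'}$ by
$$\operatorname{wt}\det\mathbb A^{<0}-\operatorname{wt}\det\mathbb B^{<0}=\operatorname{wt}\det\mathbb T^{<0}.$$
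Since $F$ is graded free near $y$, this proves (2). ∎

## Appendix B. Two estimates on the Hitchin base

Let $H^\star\subset H^{ell}$ be the open set where $\widetilde X_a$ is integral and every reflection fixes a smooth point of it. It contains $H^0$.

**Lemma B.1.** *The complement of $H^\star$ has codimension at least two, and that of $H^\heartsuit$ has codimension at least four. Over $H^\star$, each component of $\mathcal T$, $\check{\mathcal T}$ and $\mathcal M$ has geometrically integral fibers.*

*Proof.* For the first two claims we may ignore the central coordinates. Evaluation at four points of $X$ is surjective, and outside $H^\heartsuit$ the discriminant vanishes at all four. This gives the second claim.

Let $a$ be a general point of a component of $H\setminus H^0$. It fails to be transversal to the discriminant at some $x\in X$, and this depends only on its $1$-jet at $x$.

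Choose $b$ in the Hitchin base of $L(-x)$ whose cameral cover is smooth, and unramified over $x$. As a point of $H$, it lies in $H^\star$ and has zero $1$-jet at $x$. So the points $a+t\cdot b$, for the weighted scaling action, lie in the same component as $a$. For general $t$ they lie in $H^\star$, because $t^{-1}\cdot a+b$ tends to $b$. This gives the first claim.

On $H^\star$ the monodromy group and its inertia subgroup both equal $W$. Ngô's formula [N, 4.10.3] then gives $\pi_0(\mathcal T_a)=\pi_1(G)$, and likewise for $\check G$. The claim for $\mathcal M$ follows from Proposition 2.1(1) and (4). ∎

The next lemma is a Severi-type inequality. For $\delta$-regularity of canonical and logarithmic Higgs bundles, compare [CFHM].

Let $f:C\to X$ be the projection. Let $r'$ be the rank of $\mathcal V=(f_*\mathcal O_C\otimes\mathfrak t)^{W_C}$, so that $r'=r$ exactly when $a\in H^\heartsuit$. Put $\kappa(a)=1$ if $a\in H^\heartsuit$ is ramified over a point of $\Sigma$, and $\kappa(a)=0$ otherwise.

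**Lemma B.2.** *A special point over $a$ has codimension at least $D+s(a)$, where*
$$s(a)=(r-r')(l-2g+2)+\dim\mathfrak a-z+\kappa(a).$$

*Proof.* The differential of $\alpha\mapsto\alpha_T|_C$ is the surjection
$$H^1(\widetilde X_a,\mathfrak t\otimes\mathcal O)^W\to H^1(X,\mathcal V).$$
So a special point has codimension at least $b=h^1(\mathcal V)$ in its fiber. Let $S$ be the closure of its image in $H$. Since $\dim H=D+r(l-2g+2)-z$, it suffices to prove
$$\dim S\le b-\dim\mathfrak a+r'(l-2g+2)-\kappa(a).$$

After a generically étale base change, the curves $C$ form a smooth $W_C$-equivariant family over $S$. This family maps to the total space of $\mathfrak t\otimes L$. In local coordinates $(x,\vartheta)$ on that space, $d\vartheta\wedge dx$ is a well-defined two-form with values in $\mathfrak t\otimes L\otimes\omega_X^{-1}$. Contracting its pullback with tangent vectors gives a map
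$$T_aS\to H^0\big(C,\mathfrak t\otimes\omega_C\otimes f^*(L\omega_X^{-1})\big)^{W_C}=H^0(X,\mathcal V^\vee\otimes L).$$
At a general point of $C$, the image of $v$ is $\partial_v\vartheta\,dx$. If this vanishes then $\partial_va=0$, so the map is injective.

Since $L\omega_X^{-1}(-y)$ is ample for every $y\in X$, the bundle $\mathcal V^\vee\otimes L$ is globally generated and has no $H^1$. We have $h^0(\mathcal V)=\dim\mathfrak a$. By Riemann–Roch, the target has dimension $b-\dim\mathfrak a+r'(l-2g+2)$.

Now let $\kappa(a)=1$. Some root $\gamma$ vanishes at a point $p$ over $y\in\Sigma$, throughout the family. After shrinking $S$, the map $f$ is given near $p$ by $x=\tau^n$, and $\partial_v\vartheta$ is regular in $\tau$.

If $n=1$, the image satisfies the condition $\gamma(\partial_v\vartheta)(p)=0$. If $n>1$, it lies in the invariants of $\mathfrak t\otimes f^*\omega_X$. These form a proper submodule of the invariants of $\mathfrak t\otimes\omega_C$, because the inertia group acts nontrivially on $\mathfrak t$.

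In both cases the image lies in a proper subsheaf of a globally generated bundle. So its dimension drops by at least one. ∎
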